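# CRITICAL POINTS ON THE BOUNDARIES OF ROTATION DOMAINS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f$ be a holomorphic map with a Siegel disk or Herman ring $G$, and let $B$ be a component of the boundary of $G$ that lies in the domain of $f$. We prove that if the rotation number satisfies Herman's condition, in particular if it is diophantine, then $B$ contains a critical point. This applies to all polynomials and all rational maps of degree at least two. For an arbitrary rotation number, we prove that if $B$ contains no critical point, then $f$ is injective on $B$.

## 1. INTRODUCTION

Let $f:U\to\overline{\mathbf C}$ be a holomorphic map on an open subset of the Riemann sphere. A *rotation domain* of $f$ is a domain $G\subset U$ with the following two properties.

(1) The map $f:G\to G$ is conformally conjugate to an irrational rotation $\zeta\mapsto e^{2\pi i\alpha}\zeta$, either of the unit disk $\mathbf D$ or of an annulus of finite modulus. Accordingly $G$ is a *Siegel disk* or a *Herman ring*, and $\alpha$ is its *rotation number*.

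(2) No larger domain in $U$ is mapped bijectively onto itself by $f$.

For a rational map of degree at least two, Montel's theorem shows that the invariant Siegel disks and Herman rings of the Fatou set satisfy (2). Every other invariant component of the Fatou set contains a critical point. A rotation domain cannot contain one, so one looks for it on the boundary.

**Question.** For which rotation numbers must the boundary of a rotation domain contain a critical point?

The problem goes back to Douady [D]. Examples of Ghys and Herman show that some arithmetic hypothesis is needed, even for quadratic polynomials. Let $\mathcal H$ be the set of irrational $\alpha$ such that every analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to a rotation. The conjecture, often attributed to Herman, is that for rational maps the hypothesis $\alpha\in\mathcal H$ suffices; see [CR, §1] and [DLZ, Conjecture III]. Ghys [G] proved this when the boundary is a Jordan curve, and Herman [H] weakened that assumption.

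**Theorem** (Herman, 1985). *If a rational map of degree at least two is injective on the boundary of an invariant Siegel disk with rotation number in $\mathcal H$, then that boundary contains a critical point.*

For polynomials, Rogers [R1] announced that a boundary without critical points is always mapped injectively, and hence that diophantine rotation numbers force a critical point. The full account [R2] leaves one alternative open: the boundary might be a Lakes of Wada continuum with a critical point in one of the lakes.

The conjecture is known for unicritical polynomials [H] and for polynomials with two finite critical values [CR]; see [BF] for an entire analogue. Zhang [Z2], extending work of Petersen and Zakeri, treated polynomials whose rotation numbers have partial quotients satisfying $\log a_n=O(\sqrt n)$. Graczyk and Świątek [GS] treated relatively compact Siegel disks of arbitrary holomorphic maps when $\alpha$ has bounded type; see also [Z1]. More recently, injectivity on the boundary has been established for quadratic polynomials [DL] and for polynomials of Zakeri type [DLZ].

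We prove the conjecture with no restriction on the map. In both theorems below, $G$ is a rotation domain of $f:U\to\overline{\mathbf C}$, and $B$ is a component of $\partial G$ contained in $U$.

**Theorem 1.** *If $B$ contains no critical point of $f$, then $f$ is injective on a neighborhood of $B$.*

**Theorem 2.** *If the rotation number of $G$ belongs to $\mathcal H$, then $B$ contains a critical point of $f$.*

Applying Theorem 2 to an iterate gives the following.

**Corollary.** *Let $f$ be a rational map of degree at least two, and let $B$ be a boundary component of a Siegel disk or Herman ring of period $p$ with rotation number in $\mathcal H$. Then one of $B,f(B),\dots,f^{p-1}(B)$ contains a critical point of $f$.*

**Comments.** By the theorem of Herman and Yoccoz, $\mathcal H$ contains every diophantine number; see [Y] for its arithmetic description. The class $\mathcal H$ is optimal among Brjuno numbers of sufficiently high type, already for quadratic polynomials [SY, Che]. The hypothesis $B\subset U$ is needed, since $e^{2\pi i\alpha}(e^z-1)$ has no critical points. We do not claim that $B$ is a Jordan curve, which is false in this generality [C].

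The proof follows the invariant curves of $G$ as they approach $B$. The inverse of $f$ continues across the narrow parts of the region beyond such a curve, and can be obstructed only by a part containing a disk of definite size. Among these disks we choose the one cut off by the arc that is shortest in the linearizing coordinate. Distortion can be controlled up to that scale, and an argument in the spirit of Denjoy shows that the scale cannot tend to zero.

Several ingredients have earlier sources. Working from inside $G$ and summing distortion by means of area are ideas of [GS]. The shortest arc argument in Lemma 4 comes from the real bounds of Świątek [S] and Herman for circle maps. The external circle map of Section 4 is the device of Ghys and Herman, developed further by Pérez-Marco [PM].

## 2. INVERSE BRANCHES ALONG INVARIANT CURVES

**For the rest of the paper we assume that $B\subset U$ contains no critical point.**

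Let $\varphi$ be the linearizing parametrization of $G$, chosen so that $B$ is its cluster set as $|\zeta|\to1$. For a ring this may replace $\alpha$ by $-\alpha$, which is harmless because $\mathcal H=-\mathcal H$. Fix a circle $|\zeta|=r_0$ in the domain of $\varphi$, and conjugate $f$ by a Möbius map so that $\infty\in\varphi(\{|\zeta|<r_0\})$. For $r_0\le r<1$ put

$$\gamma_r=\varphi(\{|\zeta|=r\}),\qquad A_r=\varphi(\{r<|\zeta|<1\}),$$

and let $\Omega_r$ be the bounded complementary domain of $\gamma_r$. Then $\Omega_r$ is the disjoint union

$$\Omega_r=A_r\cup B\cup L,$$

where $L$ is the union of the bounded complementary domains of $B$. Note that $f(B)=B$.

Write $F=(f|_G)^{-1}$. An *inverse branch* is a holomorphic map $g$ with values in $U\cap\mathbf C$ such that $f\circ g=\mathrm{id}$. It is necessarily univalent. Since $f$ has no critical point on the compact invariant set $\overline{A_{r_0}}$, there is $\varepsilon>0$, independent of $r$, such that

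$$\text{the germ of $F$ at any $x\in\gamma_r$ extends to an inverse branch on } D(x,2\varepsilon). \tag{2.1}$$

Here $D(x,t)$ is the Euclidean disk. The difficulty is that the branches at two nearby points of $\gamma_r$ might disagree.

Fix $r$ for now, and write $\gamma=\gamma_r$ and $\Omega=\Omega_r$. Because $f(\gamma)=\gamma$, an inverse branch on a connected subset of $\Omega$ that takes one value in $\Omega$ takes all its values there.

An *arc* will mean a closed, nondegenerate, proper subarc of $\gamma$. Let $\mu$ be the $f$-invariant probability measure on $\gamma$, let $\omega(z,\cdot)$ be harmonic measure in $\Omega$, and let $\delta(z)=\operatorname{dist}(z,\gamma)$. For an arc $T$, the set

$$P(T)=\{z\in\Omega:\omega(z,T)>1/2\}$$

is the hyperbolic half-plane bordering on $T$. Define a measure on $\gamma$ by

$$\nu(T)=\frac{128}{\pi\varepsilon^2}\int_\Omega\omega(w,T)\,dA(w),$$

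where $dA$ is Euclidean area. Its total mass is at most

$$V=\frac{128}{\pi\varepsilon^2}\operatorname{area}(\Omega_{r_0}),$$

which does not depend on $r$.

We use the following classical fact. There is an absolute constant $M$ such that, whenever $\omega(z,T)\ge1/2$, some hyperbolic geodesic ray from $z$ to an interior point of $T$ lies in $D(z,M\delta(z))$. See [P, Corollary 4.18]. It also follows from the uniform $H^{1/4}$ bound for normalized univalent functions and the Hardy–Littlewood maximal theorem.

Put $\lambda_0=\varepsilon/(M+16)$, fix $\lambda\in(0,\lambda_0]$, and set

$$Z=\{z\in\Omega:\delta(z)\ge\lambda\}.$$

Call an arc $T$ *narrow* if $P(T)\cap Z=\varnothing$.

**Lemma 1.** *If $T$ is narrow, then $F$ continues from $T$ to an inverse branch $F_T$ on a neighborhood of $\overline{P(T)}$. For each $z\in\overline{P(T)}\cap\Omega$, we have $F_T(z)\in\Omega$, and the germ of $F_T$ at $z$ extends to an inverse branch on $D(z,\varepsilon)$.*

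*Proof.* Suppose that $F$ continues from the interior of a subarc $T'\subset T$ to an inverse branch $g$ on $P(T')$. Given $z\in P(T')$, take a geodesic ray as above from $z$ to an interior point $x$ of $T'$. The ray stays in $P(T')$ by convexity, and it lies in $D(z,\varepsilon)\subset D(x,2\varepsilon)$. Along it, $g$ agrees with the branch (2.1) at $x$. Hence the germ of $g$ at $z$ extends to an inverse branch on $D(z,\varepsilon)$.

Since $P(T')$ is a Jordan domain, there is $\eta\in(0,\varepsilon/2)$ such that any two of its points at distance less than $2\eta$ are joined in it by a path of diameter less than $\varepsilon$. The extensions to the disks $D(z,\eta)$, $z\in P(T')$, therefore agree on overlaps. They continue $g$ to a neighborhood of $\overline{P(T')}$.

Now let $T'$ grow continuously from a point to $T$. At first $\overline{P(T')}\subset G$, so $F$ is defined near $\overline{P(T')}$. The existence of a continuation near $\overline{P(T')}$ is an open condition, and we have just shown that it passes to increasing limits. Thus it holds for $T$.

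The argument with the ray now applies to every $z\in\overline{P(T)}\cap\Omega$. Finally, $F_T$ maps this connected set into $\Omega$, since it does so near $T$. ∎

The next lemma says that $F_T$ is almost a hyperbolic contraction, with an error controlled by the finite measure $\nu$.

**Lemma 2.** *If $T$ is narrow and $\omega(z,T)=1/2$, then the derivative of $F_T$ at $z$ has norm at most $e^{\nu(T)}$ in the hyperbolic metric of $\Omega$.*

*Proof.* Let $O$ be the component of $\Omega\cap D(z,\varepsilon)$ containing $z$. It is simply connected, and by Lemma 1 the germ of $F_T$ at $z$ extends to a holomorphic map $O\to\Omega$. By the Schwarz lemma the norm is at most $e^k$, where $e^k$ is the ratio of the conformal radii of $\Omega$ and $O$ at $z$.

Let $u(w)=-\log|w-z|+O(1)$ be the Green function of $\Omega$ with pole $z$. Let $\chi$ be a Lipschitz function that equals $1$ on $D(z,\varepsilon/2)$, vanishes outside $D(z,\varepsilon)$, and satisfies $|\nabla\chi|\le2/\varepsilon$. Put $E_t=\{u\ge t\}$. For large $t$, Green's formula and the identity

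$$|\nabla(\chi u)|^2=u^2|\nabla\chi|^2+\nabla u\cdot\nabla(\chi^2u)$$

give

$$\int_{\Omega\setminus E_t}|\nabla(\chi u)|^2\,dA=2\pi t+\int_\Omega u^2|\nabla\chi|^2\,dA.$$

The annulus $O\setminus E_t$ has modulus $(t-k+o(1))/2\pi$, and $\chi u$ takes the values $t$ and $0$ on its two boundary components. By the Dirichlet principle, the left side is at least

$$\frac{2\pi t^2}{t-k+o(1)}=2\pi t+2\pi k+o(1).$$

Letting $t\to\infty$, we obtain

$$k\le\frac{2}{\pi\varepsilon^2}\int_{\Omega\setminus D(z,\varepsilon/2)}u^2\,dA. \tag{2.2}$$

Let $\psi:\mathbf D\to\Omega$ be conformal with $\psi(0)=z$. Since $\delta(z)\le\lambda$, Koebe's theorems give $|\psi(\zeta)-z|\le8\delta(z)<\varepsilon/2$ for $|\zeta|\le1/2$. So every point $w=\psi(\zeta)$ in the region of integration in (2.2) has $|\zeta|>1/2$. At such a point, Harnack's inequality gives $\omega(w,T)\ge(1-|\zeta|)/4$, whence

$$u(w)=-\log|\zeta|\le2(1-|\zeta|)\le8\,\omega(w,T).$$

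Thus $u(w)^2\le64\,\omega(w,T)$, and (2.2) yields $k\le\nu(T)$. ∎

For an arc $T$, let $s_T$ map $\Omega$ conformally onto the strip $\{0<\operatorname{Im}s<\pi\}$, sending the interior of $T$ to $\mathbf R$. Then

$$\operatorname{Im}s_T=\pi\bigl(1-\omega(\cdot,T)\bigr).$$

If $I$ is an arc in the interior of $T$, its *Poincaré length* $[I:T]$ is the length of the interval $s_T(I)$.

**Lemma 3.** *Let $T$ be narrow. For every arc $I$ in the interior of $T$ and every $z\in P(T)$,*

$$[F(I):F(T)]\le e^{\nu(T)}[I:T], \tag{2.3}$$

$$1-\omega\bigl(F_T(z),F(T)\bigr)\le e^{\nu(T)}\bigl(1-\omega(z,T)\bigr). \tag{2.4}$$

*Proof.* The map $g=s_{F(T)}\circ F_T\circ s_T^{-1}$ is real on $\mathbf R$, so it extends by reflection to $\{|\operatorname{Im}s|\le\pi/2\}$. The hyperbolic density of the strip $\{0<\operatorname{Im}s<\pi\}$ is $1/\sin(\operatorname{Im}s)$. On the line $\operatorname{Im}s=\pi/2$, Lemma 2 therefore gives

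$$|g'(s)|\le e^{\nu(T)}\sin(\operatorname{Im}g(s))\le e^{\nu(T)}.$$

By symmetry the same bound holds on $\operatorname{Im}s=-\pi/2$.

Since $\gamma$ is analytic and $F$ is conformal at the endpoints of $T$, we have $g'(s)\to1$ as $\operatorname{Re}s\to\pm\infty$. The maximum principle now gives $|g'|\le e^{\nu(T)}$ throughout. Integrating horizontally gives (2.3), and integrating vertically gives (2.4). ∎

## 3. INJECTIVITY ON THE BOUNDARY

Let $p_n/q_n$ be the convergents of $\alpha$, and put $\beta_n=|q_n\alpha-p_n|$, with $\beta_{-1}=1$. We need two standard facts about the points $j\alpha$ of $\mathbf R/\mathbf Z$. Those with $0\le j<q_{n+1}$ are at mutual distance at least $\beta_n$. Those with $0\le j<q_n+q_{n+1}$ meet every closed interval of length $\beta_n$.

**Lemma 4.** *There is $K>1$, depending only on $V$, with the following property. Suppose that all arcs of $\mu$-measure at most $\ell\le1/2$ are narrow. Let $\beta=\beta_n\le\ell/10$, let $z_0\in Z$, and write $|\cdot|=\omega(z_0,\cdot)$. If $I$ and $J$ are adjacent arcs with $\mu(I)\le\beta$ and $\mu(J)\ge3\beta$, then*

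$$|I|+|J|\le K|J|.$$

*Proof.* We may assume that $\mu(I)=\beta$ and $\mu(J)=3\beta$.

Let $S$ be an arc with $\mu(S)=2\beta$. Let $S^-$ and $S^+$ be the adjacent arcs of the same $\mu$-measure, and put $\widehat S=S^-\cup S\cup S^+$. This arc is narrow, so $|\widehat S|\le1/2$. Computing in the unit disk gives

$$[S:\widehat S]=\log\frac{\sin\pi(|S^-|+|S|)}{\sin\pi|S^-|}+\log\frac{\sin\pi(|S^+|+|S|)}{\sin\pi|S^+|}.$$

Each quotient is at least $1$, and it lies between $\frac2\pi(1+|S|/|S^\pm|)$ and $1+|S|/|S^\pm|$.

Choose $S$ so that $|S|$ is minimal. Then $[S:\widehat S]\le\log4$. Put $S_j=F^j(S)$ for $0\le j<2q_{n+1}$. The arcs $\widehat S_j$ are narrow and cover each point at most $14$ times, so $\sum_j\nu(\widehat S_j)\le14V$. By (2.3),

$$[S_j:\widehat S_j]\le e^{14V}\log4.$$

Consequently $1+|S_j|/|S_j^\pm|\le K$, where $K=\frac\pi2\exp(e^{14V}\log4)$.

For some $j$, the initial point of $S_j$ lies in the arc of $\mu$-measure $\beta$ immediately preceding $I$. Then $I\subset S_j$, and $J$ contains $S_j^-$ or $S_j^+$. The lemma follows. ∎

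We come to the main step.

**Proposition 5.** *For each $\lambda\in(0,\lambda_0]$ there is $\ell_0\in(0,1/2]$ such that, for every $r\in[r_0,1)$, all arcs of $\gamma_r$ of $\mu$-measure at most $\ell_0$ are narrow.*

*Proof.* If $Z$ is empty, every arc is narrow. Otherwise put

$$\ell=\ell(r)=\min\{\mu(T):\omega(z,T)\ge1/2\text{ for some }z\in Z\}.$$

Since $Z$ is compact, the minimum is attained at some pair $(z_0,T_0)$, and $0<\ell\le1/2$. An arc of harmonic measure greater than $1/2$ can be shortened. Hence $\omega(z_0,T_0)=1/2$, and every arc of $\mu$-measure at most $\ell$ is narrow. We must bound $\ell(r)$ from below.

Choose $n$ with

$$10\beta_n\le\ell<10\beta_{n-1},$$

and write $\beta=\beta_n$, $q=q_n$ and $|\cdot|=\omega(z_0,\cdot)$. Below, $c$ denotes positive constants depending only on $V$.

*Step 1: $F^q$ does not contract the middle of $T_0$ very much.* Put $\eta=1/(8K^4)$. Let $I$ be the arc obtained from $T_0$ by removing a piece of harmonic measure $\eta$ from each end. Then $|I|\ge1/4$.

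We claim that $\mu(I)\ge4\beta$. Otherwise one of the end pieces has $\mu$-measure at least $3\beta$. Adding $I$ to it in four steps and applying Lemma 4 each time gives $|I|\le K^4\eta=1/8$, which is false.

The map $F^q$ moves $\gamma$ by $\beta$ in the measure $\mu$. So $I\cap F^q(I)$ has $\mu$-measure at least $3\beta$, and the rest of $I$ is an adjacent piece of $\mu$-measure $\beta$. Lemma 4 gives

$$|F^q(I)|\ge|I|/K. \tag{3.1}$$

*Step 2: pulling back a region bordering on $T_0$.* All the arcs $T_j=F^j(T_0)$ are narrow. Since $\ell<10\beta_{n-1}$, those with $0\le j<q$ cover each point of $\gamma$ at most $10$ times. Thus

$$\sum_{j<q}\nu(T_j)\le10V,\qquad \sum_{j<q}\omega(z,T_j)\le10\quad(z\in\Omega).$$

The second inequality shows that no point lies in more than $20$ of the sets $P(T_j)$, $j<q$. Put

$$W=\{z\in\Omega:1-\omega(z,T_0)<\tfrac12e^{-10V}\}.$$

By (2.4) and induction, the compositions $g_j=F_{T_{j-1}}\circ\dots\circ F_{T_0}$, with $g_0=\mathrm{id}$, are defined on $W$ and satisfy $g_j(W)\subset P(T_j)$ for $0\le j\le q$. They are univalent, $f\circ g_j=g_{j-1}$, and

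$$\sum_{j=0}^{q-1}\operatorname{area}g_j(W)\le20\operatorname{area}(\Omega_{r_0}). \tag{3.2}$$

*Step 3: $g_q(W)$ contains a disk of definite size.* Let $\psi:\mathbf D\to\Omega$ be conformal with $\psi(0)=z_0$, and put $\Phi=\psi^{-1}\circ g_q\circ\psi$. By (3.1), there is a point $\xi\in\psi^{-1}(I)$ with $|\Phi'(\xi)|\ge1/K$.

The set $\psi^{-1}(W)$ is the crescent between the semicircle $\psi^{-1}(T_0)$ and a circular arc meeting it at angle $\frac\pi2e^{-10V}$. The point $\xi$ is at distance at least $c$ from the corners. So there is $t\in(0,1/4)$, depending only on $V$, such that

$$\mathbf D\cap D(\xi,2t)\subset\psi^{-1}(W).$$

The map $\Phi$ omits $0$, because $z_0\notin P(T_q)$. It therefore extends by reflection to a univalent holomorphic function on $D(\xi,2t)$.

Put $\zeta=(1-t)\xi$. Koebe's distortion theorem gives $|\Phi'(\zeta)|\ge c$. Since $\Phi$ maps $D(\zeta,t)$ univalently into $\mathbf D$, we also have

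$$|\Phi'(\zeta)|\le1/t,\qquad 1-|\Phi(\zeta)|\ge t|\Phi'(\zeta)|/4\ge c.$$

It follows that $|\psi'(\zeta)|$ and $|\psi'(\Phi(\zeta))|$ are both comparable to $|\psi'(0)|$, with constants depending only on $V$. Moreover $|\psi'(0)|\ge\delta(z_0)\ge\lambda$.

Let $w=\psi(\Phi(\zeta))$. The one-quarter theorem for $\psi\circ\Phi$ on $D(\zeta,t)$, together with the chain rule, gives

$$D(w,c\lambda)\subset g_q(W),\qquad |(f^q)'(w)|\ge c. \tag{3.3}$$

Fix this value of $c$. The iterates $f,\dots,f^q$ are defined and univalent on $D(w,c\lambda)$, and (3.2) gives

$$\sum_{j=1}^{q}\operatorname{area}f^j\bigl(D(w,c\lambda)\bigr)\le20\operatorname{area}(\Omega_{r_0}). \tag{3.4}$$

*Step 4: letting $r$ vary.* Suppose that $\ell(r)\to0$ along some sequence of radii. The corresponding integers $q=q(k)$ tend to infinity. The corresponding points $w_k$ lie in the bounded set $\Omega_{r_0}$, so we may assume that they converge to a point $w_*$. For large $k$, the disk $D_*=D(w_*,c\lambda/2)$ satisfies

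$$D(w_k,c\lambda/4)\subset D_*\subset D(w_k,c\lambda).$$

Hence every iterate of $f$ is defined and univalent on $D_*$. By (3.4), the series $\sum_j\operatorname{area}f^j(D_*)$ converges. But (3.3) gives

$$\operatorname{area}f^{q(k)}(D_*)\ge\pi(c\lambda/4)^2c^2$$

for all large $k$, so the terms of that series do not tend to zero. This contradiction proves the proposition. ∎

Before assembling the branches $F_T$, we note that

$$\sup\{\operatorname{dist}(z,\gamma_r):z\in A_r\cup B\}\to0\qquad(r\to1). \tag{3.5}$$

Indeed, the compact sets $\varphi(\{r_0\le|\zeta|\le r\})$ lie outside $\Omega_r$ and increase to a dense subset of the compact set $\overline{A_{r_0}}$.

**Lemma 6.** *The set $L$ is not empty.*

*Proof.* Suppose that it is. By (3.5), $Z$ is empty for $r$ close to $1$, so every arc is narrow. Let $T$ increase to $\gamma_r$ minus a point. The sets $P(T)$ exhaust $\Omega_r$, and Lemma 1 yields an inverse branch $\Omega_r\to\Omega_r$.

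This branch agrees with $F$ on $A_r$ by the identity theorem, so it is proper and hence onto. Then $G\cup\Omega_r$ is a domain in $U$ that $f$ maps bijectively onto itself, contrary to the maximality of $G$. ∎

*Proof of Theorem 1.* Choose $z_*\in L$ and a positive $\lambda\le\min(\lambda_0,\operatorname{dist}(z_*,B))$. Then $z_*\in Z$ for every $r$. Let $\psi_r:\mathbf D\to\Omega_r$ be conformal with $\psi_r(0)=z_*$ and $\psi_r'(0)>0$.

Take $\ell_0$ from Proposition 5, and fix $\beta=\beta_n\le\ell_0/10$. An arc $J$ with $\mu(J)\ge3\beta$ can be enlarged to all of $\gamma_r$ by adding at most $\lceil1/\beta\rceil$ arcs of $\mu$-measure at most $\beta$. By Lemma 4,

$$\omega(z_*,J)\ge K^{-\lceil1/\beta\rceil}.$$

Put $c_0=\frac12K^{-\lceil1/\beta\rceil}$. Every arc $T$ with $\omega(z_*,T)=c_0$ then has $\mu(T)<3\beta$, so it is narrow. The union of the sets $P(T)$ over these arcs is

$$N_r=\psi_r(\{\rho<|\zeta|<1\}),$$

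where $\rho\in(0,1)$ depends on $c_0$ but not on $r$.

If two of these half-planes meet, their intersection is hyperbolically convex and borders on a common subarc of $\gamma_r$. So the branches $F_T$ agree on overlaps, and they define a single inverse branch $N_r\to\Omega_r$.

Put $Q_r=\psi_r(\{|\zeta|\le\rho\})$. Since $\psi_r'(0)\ge\lambda$, Koebe's theorems bound $\operatorname{dist}(Q_r,\gamma_r)$ from below independently of $r$. By (3.5) we can therefore fix $r_1$ with

$$Q_{r_1}\subset L,\qquad A_{r_1}\cup B\subset N_{r_1}. \tag{3.6}$$

The inverse branch on $N_{r_1}$ agrees with $F$ on the connected set $A_{r_1}$, and from now on we call it $F$ as well. The identity $F\circ f=\mathrm{id}$ holds on $A_{r_1}$. Since $B\subset\partial A_{r_1}$, the identity theorem shows that it holds on a neighborhood of $B$. Thus $f$ is injective there. ∎

## 4. THE TOPOLOGY OF THE BOUNDARY

The same construction rules out the Lakes of Wada alternative of [R2], and it supplies the circle map needed for Theorem 2. For polynomials, the assertion below about periodic points was announced in [R1].

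**Theorem 3.** *If $B\subset U$ contains no critical point, then $B$ has exactly two complementary domains and is the boundary of each. Moreover, $B$ contains no periodic point.*

*Proof.* The unbounded complementary domain of $B$ contains $G$, so its boundary is $B$.

Let $z_*$ and $z'$ be any two points of $L$. Carry out the preceding proof with the additional requirement $\lambda\le\operatorname{dist}(z',B)$. Then $z'\in Z$ for every $r$, so $z'\notin N_{r_1}$. Both points therefore lie in the connected set $Q=Q_{r_1}$, which is contained in $L$ by (3.6). Thus $L$ is connected. Being a complementary domain of a continuum, it is simply connected.

The open maps $f$ and $F$ are mutually inverse bijections of $A_{r_1}\cup B$, so they preserve its interior $A'$. Then $f$ maps the domain $G\cup A'$ bijectively onto itself. By maximality $A'\cap B=\varnothing$, which says that $\partial L=B$.

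We next construct the circle map. By Carathéodory's kernel theorem, the maps $\psi_r$ converge locally uniformly, as $r\to1$, to a conformal map $\psi:\mathbf D\to L$. Their inverses converge locally uniformly on $L$.

Let $r\ge r_1$. The injective map $F:\Omega_{r_1}\setminus Q\to\Omega_{r_1}$ carries each of the sets $\Omega_{r_1}\setminus\Omega_r$ and $\Omega_{r_1}\setminus L$ onto itself. Hence

$$F(\Omega_r\setminus Q)\subset\Omega_r,\qquad F(L\setminus Q)\subset L.$$

At most one point is sent by $F$ to $z_*$, and such a point lies in $L$. Choose $\rho_1<1$ so that $\psi(\{|\zeta|<\rho_1\})$ contains $Q$ and this point, if it exists. By the Schwarz lemma, $\psi_r(\{|\zeta|<\rho_1\})$ contains them too. Thus

$$h_r=\psi_r^{-1}\circ F\circ\psi_r\qquad\text{and}\qquad h=\psi^{-1}\circ F\circ\psi$$

are univalent maps of $\{\rho_1<|\zeta|<1\}$ into $\mathbf D\setminus\{0\}$, and $h_r\to h$ locally uniformly.

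Each $h_r$ extends by reflection to a univalent function on $\{\rho_1<|\zeta|<1/\rho_1\}$. Its restriction to the unit circle has rotation number $\alpha$, since $F$ rotates by $-\alpha$, while $\psi_r$ and $\varphi$ orient $\gamma_r$ oppositely. The extensions converge locally uniformly off the unit circle, and hence across it by the maximum principle. The limit is univalent by Hurwitz's theorem. So $h$ extends to an analytic diffeomorphism of the circle, and by continuity its rotation number is $\alpha$.

Suppose that $B$ contains a periodic orbit. Its image under $\psi_r^{-1}$ is a periodic orbit of $h_r$. As $r\to1$ this orbit approaches the unit circle, because $\psi_r\to\psi$ and $B\cap L=\varnothing$. In the limit we obtain a periodic point of $h$ on the circle. This is impossible, since $\alpha$ is irrational. ∎

*Proof of Theorem 2.* Suppose that $\alpha\in\mathcal H$ and that $B$ contains no critical point. The circle map $h$ just constructed is then analytically conjugate to a rotation. The conjugacy extends to a neighborhood of the circle, so $h$ has an invariant Jordan curve in $\mathbf D$ surrounding $\{|\zeta|\le\rho_1\}$.

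The image of this curve under $\psi$ is an $F$-invariant Jordan curve $\gamma'\subset L$ surrounding $Q$. Let $R$ be the annulus between $\gamma_{r_1}$ and $\gamma'$. Since $L$ is simply connected, $R$ contains $A_{r_1}\cup B$.

The map $F$ is holomorphic and injective on $\overline R$, and it carries each boundary curve onto itself. Hence $F(R)=R$. It follows that $G\cup R$ is a domain in $U$, strictly larger than $G$, that $f$ maps bijectively onto itself. This contradicts the maximality of $G$. ∎
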